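\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1in]{geometry}
\usepackage{tikz-cd}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\underline{E}}
\newcommand{\Wa}{\mathrm{Wa}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Kt}{\widetilde{K}_0}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}

\title[Finiteness obstructions for proper actions]{Realizing finiteness obstructions by\\ classifying spaces for proper actions}
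\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every equivariant Wall finiteness obstruction over a finite group is realized by the classifying space for proper actions of some group. In particular, such a classifying space can be finitely dominated without having a finite model, and a group can be virtually of type $F$ without acting properly and cocompactly on any contractible complex. We deduce that smooth and PL Nielsen realization fail at an odd prime for every manifold in a certain aspherical homotopy type.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A group $\pi$ is of \emph{type $F$} if $B\pi$ has the homotopy type of a finite CW complex. When $B\pi$ is only known to be finitely dominated, Wall's obstruction in $\Kt(\ZZ\pi)$ decides whether $\pi$ is of type $F$ \cite{Wall65}. Whether this obstruction can be nonzero is an old problem going back to Serre \cite{Serre}. A negative answer is expected, because $\Kt(\ZZ\pi)$ is conjectured to vanish for all torsion-free groups.

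When a group $G$ has torsion, the role of the universal cover of $B\pi$ is played by the \emph{classifying space for proper actions} $\E G$. The relevant $K$-groups are now often nonzero, and there are two natural questions.
\begin{enumerate}
\item[(Q1)] If $\E G$ is finitely dominated, does it have a finite model?
\item[(Q2)] If $G$ has a finite index subgroup of type $F$, does $G$ act properly and cocompactly on some contractible complex?
\end{enumerate}
The first question asks whether L\"uck's equivariant finiteness obstruction \cite{Luck89} vanishes for $\E G$. It is the point left open by the algebraic criteria for finiteness properties of $\E G$ in \cite{Luck00}. The second asks for a cocompact version of Serre's theorem that groups of finite virtual cohomological dimension act properly on finite dimensional contractible complexes; see Brown's discussion in \cite{Brown79} and \cite[VIII.11]{Brown82}.

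Finite models exist for many classes of groups, including hyperbolic groups, arithmetic groups and mapping class groups (see \cite{Luck05}), and elementary amenable groups of type $FP_\infty$ \cite{KMN}. In the other direction, Leary--Nucinkis construct groups which are virtually of type $F$ and have no finite model for $\E G$ \cite{LN}. In their examples $\E G$ is not even finitely dominated, and the groups do act properly and cocompactly on contractible complexes, namely on the level sets of Bestvina--Brady \cite{BB}. To our knowledge both questions have remained open. In this paper we answer both in the negative.

\begin{introtheorem}[Theorem \ref{thm:main}]\label{intro:main}
For every prime $p\geq 23$ there is a group $G=\pi\rtimes C_p$ such that $\pi$ is of type $F$ and $\E G$ is finitely dominated, but $G$ does not act properly and cocompactly on any acyclic complex.
\end{introtheorem}

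Our approach follows the point of view of Calle--Chan--Mejia \cite{CCM}. They linearize a $G$-space to a complex of coefficient systems, and show that the $K$-theory of coefficient systems is a genuine $G$-spectrum which splits according to isotropy. The splitting lets us prescribe a finiteness obstruction one isotropy type at a time. For finite groups, the classes so obtained disappear under restriction to the trivial subgroup, and this is why $\pi$ can be of type $F$ in Theorem \ref{intro:main}. We only need $\pi_0$ of this theory, where the splitting is due to L\"uck and holds for any discrete group. It identifies the obstruction group as
\[
\Wa(\Gamma)\cong\bigoplus_{(H)}\Kt(\ZZ[W_\Gamma H]),
\]
where the sum is over conjugacy classes of finite subgroups. What we add is a way of making an arbitrary class in this group the obstruction of a classifying space.

\begin{introtheorem}[Theorem \ref{thm:realization}]\label{intro:realization}
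Let $\Gamma$ be a group with a finite model for $\E\Gamma$ and let $\alpha\in\Wa(\Gamma)$. There is a group $G=N\rtimes\Gamma$, with $N$ torsion-free, such that $\E G$ is finitely dominated and its finiteness obstruction is the image of $\alpha$ under the split injection $\Wa(\Gamma)\to\Wa(G)$. If $\Gamma$ is finite then $N$ is of type $F$.
\end{introtheorem}

The group $G$ is the kernel of a character of $A_L\rtimes(\Gamma\times\ZZ)$, where $A_L$ is the right-angled Artin group of an infinite flag complex $L$. Kernels of characters of right-angled Artin groups are the subject of \cite{BB,MMV}, finite groups acting on $L$ are used in \cite{LN}, and semidirect products with infinite $L$ are studied in \cite{KM}. Our character is nonzero both on the Artin generators and on the factor $\ZZ$. The effect is that $\E G$ is assembled from finite complexes and a single orbit of copies of $L$, so that it inherits the finiteness obstruction of $L$.

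We do not settle Serre's problem for torsion-free groups. However, the construction shows that it is equivalent to the $K$-theoretic conjecture which is usually invoked as a sufficient condition.

\begin{introtheorem}[Theorem \ref{thm:torsionfree}]\label{intro:torsionfree}
Every group with a finitely dominated classifying space is of type $F$ if and only if $\Kt(\ZZ\Gamma)=0$ for every group $\Gamma$ of type $F$.
\end{introtheorem}

Our last application concerns the \emph{generalized Nielsen realization problem}, which asks whether a finite group of outer automorphisms of the fundamental group of a closed aspherical manifold comes from a group action. In the counterexamples of Raymond--Scott the associated group extension does not exist \cite{RS}. Those of Farrell--Jones depend on the choice of an exotic smooth structure \cite{FJ}. Block--Weinberger give counterexamples in the topological category using Cappell's UNil groups, a phenomenon at the prime $2$ \cite{BW}. For groups of odd order there are positive results of Davis--L\"uck \cite{DL}. We obtain examples of odd order in which the extension exists and no change of manifold helps.

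\begin{introtheorem}[Theorem \ref{thm:nielsen}]\label{intro:nielsen}
In every sufficiently large dimension divisible by $4$ there is a closed aspherical PL manifold $M$, and an automorphism of $\pi_1(M)$ of order $23$, whose outer class is not induced by a $C_{23}$-action on any finite $C_{23}$-CW complex homotopy equivalent to $M$. In particular, it is not induced by a smooth or PL action on any closed manifold homotopy equivalent to $M$.
\end{introtheorem}

\subsection{Outline}
Section \ref{sec:background} collects what we need about coefficient systems and finiteness obstructions. In Section \ref{sec:construction} we associate a group to a finitely dominated complex and describe its classifying space for proper actions. Theorems \ref{intro:main}, \ref{intro:realization} and \ref{intro:torsionfree} are deduced from this description in Section \ref{sec:groups}. We prove Theorem \ref{intro:nielsen} in Section \ref{sec:nielsen}.

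\subsection{Notation and Conventions}
All groups are discrete, and $W_GH=N_G(H)/H$. A $G$-CW complex is \emph{proper} if its isotropy groups are finite, and \emph{finite} (or \emph{cocompact}) if it has finitely many orbits of cells. It is \emph{finitely dominated} if it is a $G$-homotopy retract of a finite proper $G$-CW complex. A model for $\E G$ is a proper $G$-CW complex whose $H$-fixed points are contractible for every finite $H\leq G$. Every proper $G$-CW complex $X$ maps to $\E G$, and the projection $X\times\E G\to X$ is a $G$-homotopy equivalence. Homology has integer coefficients.

\section{Background on finiteness obstructions}\label{sec:background}

This section reviews the equivariant finiteness obstruction and a homological invariant which detects it. We also recall how to represent a given obstruction by a complex with a cocompact action of a larger group. None of this material is new, but we include short proofs in the form we need.

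\subsection{Coefficient systems and linearization}
Let $\cO_G$ be the category of orbits $G/H$ with $H$ finite. A \emph{coefficient system} is a functor $\cO_G^{\mathrm{op}}\to\mathrm{Ab}$. The finitely generated \emph{free} coefficient systems are the finite sums of the functors $G/K\mapsto\ZZ[(G/H)^K]$, and their direct summands are the finitely generated \emph{projective} ones.

\begin{definition}
The group $\Wa(G)$ is the Grothendieck group of finitely generated projective coefficient systems modulo the classes of the free ones.
\end{definition}

Every element of $\Wa(G)$ is the class of a single projective. A homomorphism $f\colon G\to G'$ induces the functor $G/H\mapsto G'/f(H)$, and left Kan extension along it gives a functorial map $f_*\colon\Wa(G)\to\Wa(G')$.

\begin{theorem}[{\cite[\S 10]{Luck89}}]\label{thm:splitting}
There is an isomorphism $\Wa(G)\cong\bigoplus_{(H)}\Kt(\ZZ[W_GH])$, where $(H)$ runs over the conjugacy classes of finite subgroups. The summand for $H=e$ is represented by projective $\ZZ G$-modules, placed at $G/e$ and extended by zero.
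\end{theorem}

For finite $G$, this is the reduced $\pi_0$ of the splitting of \cite[Theorem A]{CCM} for the constant coefficient ring $\ZZ$.

The \emph{linearization} of a proper $G$-CW complex $X$ is the complex of coefficient systems $G/H\mapsto C_*(X^H)$. If $X$ is finitely dominated, this is chain homotopy equivalent to a bounded complex $\underline{P}_*$ of finitely generated projectives, and we set
\[
w(X)=\sum_i(-1)^i[\underline{P}_i]\in\Wa(G).
\]
The class $w(X)$ is a $G$-homotopy invariant, and it vanishes when $X$ is finite. For an inclusion $\iota\colon\Gamma\to G$ we have $w(G\times_\Gamma X)=\iota_*w(X)$. The class $w(\E G)$ is L\"uck's finiteness obstruction, and it vanishes if and only if $\E G$ has a finite model \cite[\S 14]{Luck89}.

The next lemma is the equivariant form of a trick of Mather \cite{Mather}. We call a simplicial action \emph{admissible} if the stabilizer of each simplex fixes it pointwise.

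\begin{lemma}\label{lem:mather}
The following are equivalent for a proper $G$-CW complex $X$.
\begin{enumerate}
\item $X$ is finitely dominated.
\item $X\times\RR$ is $(G\times\ZZ)$-homotopy equivalent to a finite proper $(G\times\ZZ)$-CW complex.
\end{enumerate}
The complex in (2) can be taken to be a flag simplicial complex with an admissible action.
\end{lemma}

\begin{proof}
Suppose $i\colon X\to K$ and $r\colon K\to X$ are cellular $G$-maps with $K$ finite and $ri\simeq\mathrm{id}$. The bi-infinite mapping telescope of $ir$ is a finite proper $(G\times\ZZ)$-CW complex. It is equivariantly equivalent to the telescope of $ri$, and hence to $X\times\RR$. Conversely, (2) says that $X\times S^1$ has the $G$-homotopy type of a finite complex, and $X$ is a retract of $X\times S^1$.

For the last claim, note that a cell with isotropy $H$ is attached along a map from a sphere to the $H$-fixed set of the previous stage. By induction on cells, we may replace these maps by simplicial approximations and attach simplicial mapping cones. The barycentric subdivision of the resulting simplicial complex is flag, and the action on it is admissible.
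\end{proof}

\begin{lemma}\label{lem:sum}
If $X$ is the homotopy pushout of a diagram $X_1\leftarrow X_0\to X_2$ of finitely dominated proper $G$-CW complexes, then $X$ is finitely dominated and $w(X)=w(X_1)+w(X_2)-w(X_0)$.
\end{lemma}

\begin{proof}
A homotopy pushout of finite complexes has the homotopy type of a finite complex, so the first claim follows from Lemma \ref{lem:mather}. The formula comes from the Mayer--Vietoris sequence of the linearizations.
\end{proof}

\begin{lemma}\label{lem:spheres}
Suppose $\E\Gamma$ has a finite model. Let $\underline{P}$ be a finitely generated projective coefficient system for $\Gamma$ and let $j\geq2$. There is a finitely dominated proper $\Gamma$-CW complex $Z$ such that, for every finite $H\leq\Gamma$, the space $Z^H$ is simply connected and its reduced homology is $\underline{P}(\Gamma/H)$, concentrated in degree $j$. Moreover $w(Z)=(-1)^j[\underline{P}]$.
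\end{lemma}

\begin{proof}
Let $E$ be a finite model for $\E\Gamma$. Write $\underline{P}$ as the image of an idempotent $e$ of the free coefficient system $\underline{F}$ on the orbits $\Gamma/H_1,\dots,\Gamma/H_m$. Form $K$ from $E$ by attaching, for each $i$, a copy of $\Gamma/H_i\times S^j$ along the orbit of a point of $E^{H_i}$. The fixed sets of finite subgroups in $K$ are simply connected, and their reduced homology is $\underline{F}$ in degree $j$. By the Hurewicz theorem, $e$ and $1-e$ are induced by self-maps of $K$ relative to $E$. Let $Z$ and $Z'$ be their mapping telescopes relative to $E$. Then $Z$ has the required fixed sets.

Define $K\to Z\cup_EZ'$ by sending each sphere to the sum of its images in $Z$ and $Z'$. This is a homology isomorphism between simply connected spaces on the fixed sets of all finite subgroups, so it is a $\Gamma$-homotopy equivalence. Since $Z'$ retracts onto $E$, the complex $Z$ is dominated by $K$. Finally, the linearization of $(Z,E)$ has homology $\underline{P}$ in degree $j$ only. It is therefore chain homotopy equivalent to $\underline{P}$ placed in degree $j$, which gives the value of $w(Z)$.
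\end{proof}

\subsection{The Steinitz class}\label{subsec:steinitz}
Let $Q=C_p$ for an odd prime $p$, let $\zeta$ be a primitive $p$th root of unity, and put $R=\ZZ[\zeta,1/p]$. The ring $R$ is a direct factor of $\ZZ[1/p][Q]$, so it is flat over $\ZZ Q$. It is a Dedekind domain, and $\Cl(R)=\Cl(\ZZ[\zeta])$ because the prime over $p$ is principal. A finitely generated $\ZZ Q$-module $M$ therefore has a class
\[
c(M)=[R\otimes_{\ZZ Q}M]\in K_0(R)/\ZZ=\Cl(\ZZ[\zeta]),
\]
which is additive in exact sequences. By Rim's theorem \cite{Rim}, $c$ induces an isomorphism $\Kt(\ZZ Q)\cong\Cl(\ZZ[\zeta])$. This group is nonzero exactly when $p\geq23$ \cite[Chapter 11]{Washington}.

\begin{definition}
Let $X$ be a space whose total homology is finitely generated and carries an action of $Q$. The \emph{Steinitz class} of $X$ is $c(X)=\sum_i(-1)^ic(H_i(X))$.
\end{definition}

The Steinitz class is additive for homotopy pushouts of $Q$-spaces. The following observation is the one Swan used in his solution of Steenrod's problem \cite{Swan}.

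\begin{lemma}\label{lem:swan}
If $C_*$ is a bounded complex of finitely generated permutation $\ZZ Q$-modules, then $\sum_i(-1)^ic(H_i(C_*))=0$. In particular, $c(X)=0$ for every finite $Q$-CW complex $X$.
\end{lemma}

\begin{proof}
By additivity the sum equals $\sum_i(-1)^ic(C_i)$. Each $C_i$ is a sum of copies of $\ZZ Q$ and $\ZZ$, and tensoring these with $R$ gives $R$ and $0$.
\end{proof}

\section{A group associated to a finitely dominated complex}\label{sec:construction}

Throughout this section, $\Gamma$ is a group and $Z$ is a nonempty finitely dominated proper $\Gamma$-CW complex. We construct a group $G$ containing $\Gamma$ and show that $\E G$ is glued together from a finite complex, $Z$ and $\E\Gamma$.

\subsection{The construction}
Let $\Lambda=\Gamma\times\langle t\rangle$, where $t$ has infinite order. By Lemma \ref{lem:mather} there is a flag complex $L$ with a proper, cocompact, admissible action of $\Lambda$ such that $L\simeq Z$ as $\Gamma$-spaces. Note that $L$ is finite dimensional, but is not cocompact under $\Gamma$.

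Let $A$ be the right-angled Artin group of $L$. It is generated by the vertices of $L$, with the relations that adjacent vertices commute. For a simplex $\sigma$ we write $A_\sigma\cong\ZZ^{|\sigma|}$ for the subgroup generated by the $|\sigma|$ vertices of $\sigma$, and we put $A_\emptyset=1$. The group $\Lambda$ acts on $A$ by permuting the generators.

\begin{definition}\label{def:group}
Let $\widehat{G}=A\rtimes\Lambda$, and let $\chi\colon\widehat{G}\to\ZZ$ be the homomorphism with
\[
\chi(v)=1\ \text{ for every vertex $v$ of $L$},\qquad\chi(t)=1,\qquad\chi(\Gamma)=0.
\]
We define $G=\ker\chi$.
\end{definition}

The group $\Gamma$ is contained in $G$, and the projection $\widehat{G}\to\Lambda\to\Gamma$ restricts to a retraction $r\colon G\to\Gamma$. Its kernel $N$ lies in $A\rtimes\langle t\rangle$. Right-angled Artin groups are torsion-free, so $G=N\rtimes\Gamma$ with $N$ torsion-free.

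\subsection{The action on the building}
Let $\cB$ be the geometric realization of the poset of cosets $aA_\sigma$, ordered by inclusion, where $a\in A$ and $\sigma$ is a simplex of $L$ or is empty. This is the right-angled building of $A$. The group $\widehat{G}$ acts on it by
\[
(a\lambda)\cdot bA_\sigma=a\,\lambda(b)A_{\lambda\sigma}\qquad(a\in A,\ \lambda\in\Lambda).
\]

\begin{lemma}\label{lem:cat0}
For every finite $H\leq\widehat{G}$, the fixed set $\cB^H$ is contractible.
\end{lemma}

\begin{proof}
The intervals of the poset give $\cB$ a $\widehat{G}$-invariant cubical structure. As $L$ is flag, this cube complex is simply connected and satisfies Gromov's link condition \cite{CD,Davis98}. The references treat finite $L$, and both properties pass to the increasing union over finite full subcomplexes of $L$. Thus $\cB$ is a finite dimensional CAT(0) cube complex, and in particular it is complete. A finite group of isometries of a complete CAT(0) space has a nonempty convex fixed set.
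\end{proof}

Let $\cB_+\subset\cB$ be the realization of the subposet of cosets with $\sigma\neq\emptyset$.

\begin{lemma}\label{lem:cocompact}
The $G$-CW complex $\cB_+$ is finite, and each of its isotropy groups is the product of a finitely generated free abelian group and a finite group.
\end{lemma}

\begin{proof}
Every simplex of $\cB_+$ is an $A$-translate of a chain $A_{\sigma_0}\subset\dots\subset A_{\sigma_m}$, where $\emptyset\neq\sigma_0\subset\dots\subset\sigma_m$. Since $\Lambda$ acts cocompactly on $L$, there are finitely many $\widehat{G}$-orbits of simplices.

An element $a\lambda$ stabilizes this chain if and only if $a\in A_{\sigma_0}$ and $\lambda$ stabilizes each $\sigma_i$. By admissibility, the second condition says that $\lambda$ lies in the finite group $\Lambda_{\sigma_m}$ which fixes $\sigma_m$ pointwise. This group commutes with $A_{\sigma_0}$, so the stabilizer of the chain in $\widehat{G}$ is $A_{\sigma_0}\times\Lambda_{\sigma_m}$.

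As $\sigma_0$ is nonempty, $\chi$ maps this stabilizer onto $\ZZ$. Hence the $\widehat{G}$-orbit of the chain is a single $G$-orbit. The stabilizer of the chain in $G$ is isomorphic to $\ZZ^{|\sigma_0|-1}\times\Lambda_{\sigma_m}$, and the stabilizers of its $\widehat{G}$-translates are conjugate to this one.
\end{proof}

\begin{theorem}\label{thm:pushout}
There is a finite proper $G$-CW complex $B$ and a homotopy pushout square of $G$-spaces
\[
\begin{tikzcd}
G\times_\Gamma Z\ar[r]\ar[d] & B\ar[d]\\
G\times_\Gamma\E\Gamma\ar[r] & \E G.
\end{tikzcd}
\]
\end{theorem}

\begin{proof}
The vertices of $\cB$ outside $\cB_+$ are the cosets of $A_\emptyset$. They are minimal in the poset, so no two of them are adjacent. They form the single $\widehat{G}$-orbit $\widehat{G}/\Lambda$, and the link of the identity coset is the barycentric subdivision of $L$. Therefore $\cB$ is obtained from $\cB_+$ by attaching $\widehat{G}\times_\Lambda CL$ along $\widehat{G}\times_\Lambda L$, where $CL$ is the cone on $L$.

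Because $\chi(t)=1$, we have $\widehat{G}=G\Lambda$ and $G\cap\Lambda=\Gamma$. So for any $\Lambda$-space $Y$, the $G$-space $\widehat{G}\times_\Lambda Y$ is $G\times_\Gamma Y$. This gives a pushout of $G$-CW complexes
\[
\cB=\cB_+\cup_{G\times_\Gamma L}(G\times_\Gamma CL).
\]
We take its product with $\E G$ and identify the four corners. Recall that the restriction of $\E G$ to any subgroup $S$ is a model for $\E S$.

By Lemma \ref{lem:cat0}, the product $\cB\times\E G$ is a model for $\E G$. As $L$ is a proper $\Gamma$-complex and all fixed sets of $CL$ are contractible, we have
\[
(G\times_\Gamma L)\times\E G\simeq G\times_\Gamma Z,\qquad(G\times_\Gamma CL)\times\E G\simeq G\times_\Gamma\E\Gamma.
\]
Finally, an equivariant cell $G/S\times D^n$ of $\cB_+$ contributes $(G\times_S\E S)\times D^n$ to $\cB_+\times\E G$. By Lemma \ref{lem:cocompact} there are finitely many such cells, and each $S$ has the form $\ZZ^m\times\Phi$ with $\Phi$ finite. Such a group has the finite model $\E S=\RR^m$. By induction on the cells, $\cB_+\times\E G$ is $G$-homotopy equivalent to a finite proper $G$-CW complex $B$.
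\end{proof}

\begin{remark}
Both nonzero values of $\chi$ are needed. The condition $\chi(v)=1$ makes $\cB_+$ cocompact under $G$. The condition $\chi(t)=1$ ensures that the remaining vertices form one $G$-orbit, and that their stabilizer is $\Gamma$ and not $\Gamma\times\ZZ$. Over $\Gamma\times\ZZ$ the complex $L$ is finite, and its finiteness obstruction would be lost.
\end{remark}

\section{Finiteness obstructions of groups}\label{sec:groups}

We now combine Theorem \ref{thm:pushout} with the complexes of Lemma \ref{lem:spheres}.

\subsection{Realization}
Let $\iota\colon\Gamma\to G$ denote the inclusion. Since $r\iota=\mathrm{id}$, the map $\iota_*\colon\Wa(\Gamma)\to\Wa(G)$ is split injective.

\begin{theorem}\label{thm:realization}
Let $\Gamma$ be a group with a finite model for $\E\Gamma$ and let $\alpha\in\Wa(\Gamma)$. There is a group $G=N\rtimes\Gamma$, with $N$ torsion-free, such that:
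\begin{enumerate}
\item $\E G$ is finitely dominated, and $\E(G\times\ZZ)$ has a finite model;
\item $w(\E G)=\iota_*\alpha$, so that $\E G$ has no finite model if $\alpha\neq0$;
\item if $\Gamma$ is finite, then $N$ is of type $F$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $\alpha=[\underline{P}]$, and let $Z$ be the complex of Lemma \ref{lem:spheres} with $j=3$, so that $w(Z)=-\alpha$. Let $G$ be the group of Definition \ref{def:group}. By Theorem \ref{thm:pushout} and Lemma \ref{lem:sum}, $\E G$ is finitely dominated and
\[
w(\E G)=w(B)+\iota_*w(\E\Gamma)-\iota_*w(Z)=\iota_*\alpha.
\]
The space $\E G\times\RR$ is a model for $\E(G\times\ZZ)$, and it is equivalent to a finite complex by Lemma \ref{lem:mather}. This proves (1) and (2).

Suppose that $\Gamma$ is finite, so that $\E\Gamma$ is a point. The torsion-free group $N$ acts freely on every proper $G$-complex. Dividing the square of Theorem \ref{thm:pushout} by $N$ gives an equivalence of $\Gamma$-spaces
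\begin{equation}\label{eq:cone}
\E G/N\simeq B/N\cup_ZCZ.
\end{equation}
The left side is a model for $BN$, and $B/N$ is a finite complex. Nonequivariantly $Z$ is a finite wedge of spheres, as it is simply connected with finitely generated free homology in one degree. Hence $N$ is of type $F$.
\end{proof}

\begin{example}
By Theorem \ref{thm:splitting}, any finite group $\Gamma$ with $\Kt(\ZZ[W_\Gamma H])\neq0$ for some $H$ gives a negative answer to (Q1). For instance, we can take the quaternion group of order $8$, for which $\Kt(\ZZ\Gamma)\cong\ZZ/2$. By part (1) of the theorem, the existence of a finite model for $\E G$ does not pass to direct factors.
\end{example}

\subsection{Cocompact actions on contractible complexes}
The class $w(\E G)$ does not by itself obstruct actions on contractible complexes whose fixed sets are arbitrary. For groups of prime order the Steinitz class does, because it depends only on homology.

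\begin{lemma}\label{lem:class}
Let $Q=C_p$ with $p$ odd, let $P$ be a finitely generated projective $\ZZ Q$-module, and let $Z$ be the complex of Lemma \ref{lem:spheres} for the extension of $P$ by zero, in degree $j$. Let $G=\pi\rtimes Q$ be the associated group. Then the $Q$-space $Y=\E G/\pi$ has Steinitz class $c(Y)=(-1)^{j+1}c(P)$.
\end{lemma}

\begin{proof}
By \eqref{eq:cone} we have $c(Y)=c(B/\pi)+c(CZ)-c(Z)$. The first two terms vanish by Lemma \ref{lem:swan}, and $c(Z)=(-1)^jc(P)$.
\end{proof}

\begin{theorem}\label{thm:main}
For every prime $p\geq23$ there is a group $G=\pi\rtimes C_p$ such that $\pi$ is of type $F$, the space $\E G$ is finitely dominated, and no finite proper $G$-CW complex is acyclic. More generally, the trivial $\ZZ G$-module $\ZZ$ has no finite length resolution by finitely generated permutation modules with finite stabilizers.
\end{theorem}

\begin{proof}
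Since $p\geq23$, there is a finitely generated projective $\ZZ C_p$-module $P$ with $c(P)\neq0$. Let $G$ be as in Lemma \ref{lem:class} with $j=3$. This is the group of Theorem \ref{thm:realization} for the class of $P$, so $\pi$ is of type $F$ and $\E G$ is finitely dominated.

Suppose that $C_*\to\ZZ$ is a resolution as in the statement. The cellular chains of an acyclic finite proper $G$-CW complex would be one. As $\pi$ is torsion-free, $C_*$ is a free resolution over $\ZZ\pi$. Hence the coinvariants $(C_*)_\pi$ compute $H_*(\pi)=H_*(Y)$, together with its action of $C_p=G/\pi$. They form a bounded complex of finitely generated permutation $\ZZ C_p$-modules, so $c(Y)=0$ by Lemma \ref{lem:swan}. This contradicts Lemma \ref{lem:class}.
\end{proof}

A group is said to be of \emph{type $F_*$} if it acts properly and cocompactly on a contractible complex; see for instance \cite{DZ}. The subgroup $\pi$ in Theorem \ref{thm:main} has this property, and $G$ does not.

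\begin{corollary}
Type $F_*$ is not invariant under commensurability, and hence not under quasi-isometry.
\end{corollary}

\subsection{Torsion-free groups}
For a torsion-free group $\Gamma$ we have $\E\Gamma=E\Gamma$ and $\Wa(\Gamma)=\Kt(\ZZ\Gamma)$, and $w(E\Gamma)$ is Wall's obstruction.

\begin{theorem}\label{thm:torsionfree}
The following statements are equivalent.
\begin{enumerate}
\item Every group $\pi$ for which $B\pi$ is finitely dominated is of type $F$.
\item $\Kt(\ZZ\Gamma)=0$ for every group $\Gamma$ of type $F$.
\end{enumerate}
\end{theorem}

\begin{proof}
That (2) implies (1) is well known. If $B\pi$ is finitely dominated then $\pi\times\ZZ$ is of type $F$ by Lemma \ref{lem:mather}. The group $\Kt(\ZZ\pi)$ is a retract of $\Kt(\ZZ[\pi\times\ZZ])=0$, so Wall's obstruction vanishes.

Conversely, suppose that $\Gamma$ is of type $F$ and $0\neq\alpha\in\Kt(\ZZ\Gamma)$. The group $G=N\rtimes\Gamma$ of Theorem \ref{thm:realization} is torsion-free, so $BG$ is finitely dominated but not of the homotopy type of a finite complex.
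\end{proof}

\section{Nielsen realization for aspherical manifolds}\label{sec:nielsen}

In this section we transfer the nonzero Steinitz class to a closed aspherical manifold using the reflection group trick of Davis. The trick requires a compact aspherical manifold with an honest action on its boundary, and our $Q$-space has no finite model to thicken. Instead we thicken a finite approximation, and then remove the extra homotopy by nonequivariant surgery in the interior.

Let $Q=C_{23}$. For a finitely generated projective $\ZZ Q$-module $P$, let $P^*=\mathrm{Hom}_\ZZ(P,\ZZ)$ be the contragredient module. The different of $\ZZ[\zeta]$ is principal, so $c(P^*)=-\overline{c(P)}$, where the bar denotes complex conjugation. The class group of $\ZZ[\zeta]$ has order $3$ and that of the real subfield is trivial \cite{Washington}, so conjugation acts by $-1$. We fix $P$ with $c(P)\neq0$, and then
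\[
c(P\oplus P^*)=2c(P)\neq0.
\]
Let $G=\pi\rtimes Q$ be the group of Lemma \ref{lem:class} for the module $P\oplus P^*$ and $j=4$, and let $Y=\E G/\pi$. Then $Y$ is an aspherical $Q$-space, and $c(Y)$ has order $3$. We write
\[
\mathcal{H}=\ZZ G\otimes_{\ZZ Q}(P\oplus P^*)=\bigoplus_{\gamma\in\pi}\gamma(P\oplus P^*).
\]
The \emph{hyperbolic form} on $\mathcal{H}$ is the $G$-invariant symmetric form which makes these summands orthogonal and is given on $P\oplus P^*$ by $((x,\phi),(y,\psi))\mapsto\phi(y)+\psi(x)$.

\subsection{An equivariant thickening}

\begin{lemma}\label{lem:approx}
For every even $k>\max(\dim B,4)$ there is a finite proper $k$-dimensional $G$-CW complex $B_k$, obtained from $B$ by attaching free cells, which is simply connected and has reduced homology $\mathcal{H}$, concentrated in degree $k$. Moreover, $H_k(B_k)$ is a direct summand of the free $\ZZ G$-module $C_k(B_k)$.
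\end{lemma}

\begin{proof}
By Theorem \ref{thm:pushout}, the contractible space $\E G$ is obtained from $B$ by coning off copies of the $3$-connected space $Z$, indexed by $G/Q$. So $B$ is simply connected, with reduced homology $\mathcal{H}$ in degree $4$. Choose $\mathcal{H}'$ so that $\mathcal{F}=\mathcal{H}\oplus\mathcal{H}'$ is a finitely generated free $\ZZ G$-module. By the Hurewicz theorem we can attach free $5$-cells realizing the projection $\mathcal{F}\to\mathcal{H}$. The reduced homology is then $\mathcal{H}'$ in degree $5$. Attaching free $6$-cells realizing $\mathcal{F}\to\mathcal{H}'$ leaves $\mathcal{H}$ in degree $6$. We repeat this until we reach degree $k$. Since $k>\dim B$, we have $C_k(B_k)=\mathcal{F}$, and $H_k(B_k)$ is the summand $\mathcal{H}$.
\end{proof}

\begin{proposition}\label{prop:thickening}
For every sufficiently large even $k$ there is a compact parallelizable smooth $2k$-manifold $V$ with a smooth $Q$-action such that $V\simeq B_k/\pi$ equivariantly, and such that the intersection form on $H_k(\widetilde{V})\cong\mathcal{H}$ is the hyperbolic form.
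\end{proposition}

\begin{proof}
The fixed set $F=(B/\pi)^Q$ is a nonempty finite complex which does not depend on $k$, and $B_k/\pi$ is obtained from $F$ by attaching free $Q$-cells of dimension at most $k$. Choose an even integer $a$ and a compact codimension zero submanifold $V_F\subset\RR^a$ homotopy equivalent to $F$. Assume that $k\geq a+2$. Let $U$ be a complex representation of $Q$, of real dimension $2k-a$, on whose unit sphere $Q$ acts freely.

Starting from $V_F\times D(U)$, we attach one free orbit of handles for each orbit of cells, in order of dimension. We maintain an equivariant trivialization of the tangent bundle with fiber $\RR^a\oplus U$. To see that this is possible, consider a cell of dimension $i\leq k$. The set $V_F$ and the cores of the earlier handles have dimension at most $k$. By general position, the attaching map of the cell can therefore be pushed into the free part of the boundary. As $2(i-1)<2k-1$, we can arrange that it embeds in the orbit space. Its normal bundle in the boundary is stably trivial of rank $2k-i>i-1$, and so is trivial. Since $\pi_{i-1}O(2k-i)\to\pi_{i-1}O(2k)$ is onto, the framing can be chosen so that the trivialization extends over the handle. We obtain a parallelizable $Q$-manifold $V\simeq B_k/\pi$, and $G$ acts on its universal cover preserving the orientation.

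It remains to adjust the intersection form. We regard it as the hermitian form $\lambda(x,y)=\sum_{g\in G}(x\cdot gy)g$ on $\mathcal{H}$. Each $x\cdot x$ is even, because $\widetilde{V}$ is parallelizable. The same holds for the hyperbolic form, which we denote by $\lambda_0$. Extend $\lambda_0-\lambda$ by zero on $\mathcal{H}'$ to a hermitian form on $\mathcal{F}=C_k(B_k)$, with matrix $(\nu_{il})$ in the basis of $k$-handles. The identity coefficient of $\nu_{ii}$ is even and $G$ has no elements of order $2$, so $\nu_{ii}=\mu_i+\overline{\mu_i}$ for some $\mu_i\in\ZZ G$.

Let $V_0\subset V$ be the part constructed before the $k$-handles are attached. By the same general position argument, the orbit space of the free part of $\partial V_0$ is a connected $(2k-1)$-manifold with fundamental group $G$. The attaching maps of the $k$-handles are disjoint framed embeddings of $S^{k-1}$ in this manifold. As in the proof of Wall's realization theorem \cite[Theorem 5.8]{WallBook}, there are regular homotopies from these to new disjoint framed embeddings, whose tracks have self-intersection numbers $\mu_i$ and mutual intersection numbers $\nu_{il}$.

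Attach the $k$-handles along the new embeddings. This changes neither the equivariant homotopy type nor the parallelizability of $V$. A $k$-cycle of the new manifold is obtained from a cycle of the old one by inserting the tracks in a collar of $\partial V_0$. So the intersection form changes by the restriction of $(\nu_{il})$ to $\mathcal{H}$, and it is now $\lambda_0$.
\end{proof}

The universal property of $\E G$ gives a $Q$-map $f\colon V\to Y$ which is an isomorphism on $\pi_1$.

\begin{proposition}\label{prop:surgery}
There is a compact manifold $V'$ with $\partial V'=\partial V$ and a homotopy equivalence $V'\to Y$ which agrees with $f$ on the boundary.
\end{proposition}

\begin{proof}
We forget the $Q$-action. A $\ZZ$-basis $x_1,\dots,x_m$ of $P$, together with the dual basis of $P^*$, is a $\ZZ\pi$-basis of $\pi_k(V)=\mathcal{H}$. As $V$ is parallelizable, the $x_i$ are represented by framed immersions of $S^k$ in the interior of $V$. All of their $\ZZ\pi$-valued intersection numbers vanish. Since $k$ is even and $V$ is oriented, their self-intersection numbers vanish as well. By \cite[Theorem 5.2]{WallBook} they are represented by disjoint framed embeddings. Let $V'$ be the result of surgery on these embeddings. It has fundamental group $\pi$.

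Let $V^-\subset V$ be the complement of open tubular neighborhoods of the spheres. The groups $H_i(\widetilde{V},\widetilde{V^-})$ are $(\ZZ\pi)^m$ for $i=k$ and $i=2k$, and zero otherwise. The map $H_k(\widetilde{V})\to H_k(\widetilde{V},\widetilde{V^-})$ records intersections with the $x_i$. It is onto because of the dual basis, and its kernel is spanned by the $x_i$. Hence the reduced homology of $\widetilde{V^-}$ is freely generated over $\ZZ\pi$ by parallel copies of the spheres, in degree $k$, and by the boundaries of the tubular neighborhoods, in degree $2k-1$. Gluing in the copies of $D^{k+1}\times S^{k-1}$ attaches cells of dimensions $k+1$ and $2k$ which kill exactly these generators. So $\widetilde{V'}$ is contractible.

Because $Y$ is aspherical, $f|_{V^-}$ extends over these cells. The extension is a map of aspherical spaces inducing an isomorphism on $\pi_1$, so it is a homotopy equivalence.
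\end{proof}

\subsection{The reflection group trick}
Choose a $Q$-invariant smooth triangulation of $\partial V$ \cite{Illman} and pass to its barycentric subdivision. This is a flag complex whose vertices are colored by $0,\dots,2k-1$, so that adjacent vertices have different colors and $Q$ preserves the coloring. Let $\partial_i\subset\partial V$ be the union of the dual cells of the vertices of color $i$. For a space $X$ containing $\partial V$, define
\[
D(X)=\big((\ZZ/2)^{2k}\times X\big)/\!\sim,
\]
where $(u,x)\sim(u+e_i,x)$ for $x\in\partial_i$, and $e_0,\dots,e_{2k-1}$ is the standard basis.

Davis' reflection group trick \cite{Davis83}, \cite[\S 11.1]{DavisBook} says that if $X$ is a compact aspherical PL manifold with boundary $\partial V$, then $D(X)$ is a closed aspherical PL manifold. Indeed, $D(X)$ is the quotient of his construction for the right-angled Coxeter group of the triangulation by the kernel of the coloring homomorphism to $(\ZZ/2)^{2k}$, and this kernel is torsion-free.

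\begin{theorem}\label{thm:nielsen}
For every sufficiently large even $k$ there is a closed aspherical PL manifold $M$ of dimension $2k$, and an automorphism $\varphi$ of $\pi_1(M)$ of order $23$, with the following property. There is no finite $C_{23}$-CW complex homotopy equivalent to $M$ on which a generator induces the outer class of $\varphi$.
\end{theorem}

\begin{proof}
Let $M=D(V')$, where $V'$ is the manifold of Proposition \ref{prop:surgery}. Replace $Y$ by the mapping cylinder of the $Q$-map $f|_{\partial V}$, so that $\partial V\subset Y$. Then $V'\simeq Y$ relative to $\partial V$, and so $M\simeq D(Y)$.

The group $Q$ acts on $D(Y)$, because it acts on the pair $(Y,\partial V)$ and preserves each $\partial_i$. The action has a fixed point, so a generator of $Q$ induces an automorphism $\varphi$ of $\pi_1(M)$ with $\varphi^{23}=1$. The $Q$-space $D(Y)$ is obtained from the finite $Q$-complex $D(\partial V)$ by attaching $2^{2k}$ copies of $Y$, each along the finite $Q$-complex $\partial V$. By additivity and Lemma \ref{lem:swan},
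\[
c(D(Y))=2^{2k}c(Y),
\]
which is nonzero because $c(Y)$ has order $3$. In particular $Q$ acts nontrivially on homology, so both $\varphi$ and its outer class have order $23$.

Since $M$ is aspherical, the outer class of $\varphi$ determines the action on $H_*(M)$. A finite $Q$-CW complex realizing this outer class would therefore have nonzero Steinitz class, contradicting Lemma \ref{lem:swan}.
\end{proof}

A smooth or PL action of a finite group on a closed manifold admits an invariant finite triangulation \cite{Illman}, so this completes the proof of Theorem \ref{intro:nielsen}.

\begin{remark}
The same proof works for any odd prime $p$ for which $\Cl(\ZZ[\zeta])$ contains an element $x$ such that the order of $x-\overline{x}$ is not a power of $2$. Topological actions on closed manifolds need not be cellular, and our argument does not decide whether $\varphi$ is realized by one.
\end{remark}

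\begin{thebibliography}{MMV98}

\bibitem[BB97]{BB} M. Bestvina and N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997), 445--470.

\bibitem[BW08]{BW} J. Block and S. Weinberger, \emph{On the generalized Nielsen realization problem}, Comment. Math. Helv. 83 (2008), 21--33.

\bibitem[Bro79]{Brown79} K. S. Brown, \emph{Groups of virtually finite dimension}, in Homological Group Theory, London Math. Soc. Lecture Note Ser. 36, 1979, 27--70.

\bibitem[Bro82]{Brown82} K. S. Brown, \emph{Cohomology of Groups}, Graduate Texts in Math. 87, Springer, 1982.

\bibitem[CCM23]{CCM} M. E. Calle, D. Chan and A. Mejia, \emph{A linearization map for genuine equivariant algebraic $K$-theory}, arXiv preprint, 2023.

\bibitem[CD95]{CD} R. Charney and M. W. Davis, \emph{The $K(\pi,1)$-problem for hyperplane complements associated to infinite reflection groups}, J. Amer. Math. Soc. 8 (1995), 597--627.

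\bibitem[Dav83]{Davis83} M. W. Davis, \emph{Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. 117 (1983), 293--324.

\bibitem[Dav98]{Davis98} M. W. Davis, \emph{Buildings are CAT(0)}, in Geometry and Cohomology in Group Theory, London Math. Soc. Lecture Note Ser. 252, 1998, 108--123.

\bibitem[Dav08]{DavisBook} M. W. Davis, \emph{The Geometry and Topology of Coxeter Groups}, Princeton University Press, 2008.

\bibitem[DL24]{DL} J. F. Davis and W. L\"uck, \emph{On Nielsen realization and manifold models}, Trans. Amer. Math. Soc. 377 (2024).

\bibitem[DZ26]{DZ} R. Decker and M. C. B. Zaremsky, \emph{Vietoris--Rips complexes of affine Coxeter groups}, arXiv:2610.38703, 2026.

\bibitem[FJ90]{FJ} F. T. Farrell and L. E. Jones, \emph{Smooth nonrepresentability of $\mathrm{Out}\,\pi_1M$}, Bull. London Math. Soc. 22 (1990), 485--488.

\bibitem[Ill78]{Illman} S. Illman, \emph{Smooth equivariant triangulations of $G$-manifolds for $G$ a finite group}, Math. Ann. 233 (1978), 199--220.

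\bibitem[KMN09]{KMN} P. H. Kropholler, C. Mart\'inez-P\'erez and B. E. A. Nucinkis, \emph{Cohomological finiteness conditions for elementary amenable groups}, J. Reine Angew. Math. 637 (2009), 49--62.

\bibitem[KM16]{KM} P. H. Kropholler and A. Martino, \emph{Graph-wreath products and finiteness conditions}, J. Pure Appl. Algebra 220 (2016), 422--434.

\bibitem[LN03]{LN} I. J. Leary and B. E. A. Nucinkis, \emph{Some groups of type $VF$}, Invent. Math. 151 (2003), 135--165.

\bibitem[L\"uc89]{Luck89} W. L\"uck, \emph{Transformation Groups and Algebraic $K$-Theory}, Lecture Notes in Math. 1408, Springer, 1989.

\bibitem[L\"uc00]{Luck00} W. L\"uck, \emph{The type of the classifying space for a family of subgroups}, J. Pure Appl. Algebra 149 (2000), 177--203.

\bibitem[L\"uc05]{Luck05} W. L\"uck, \emph{Survey on classifying spaces for families of subgroups}, Progr. Math. 248, Birkh\"auser, 2005, 269--322.

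\bibitem[Mat65]{Mather} M. Mather, \emph{Counting homotopy types of manifolds}, Topology 4 (1965), 93--94.

\bibitem[MMV98]{MMV} J. Meier, H. Meinert and L. VanWyk, \emph{Higher generation subgroup sets and the $\Sigma$-invariants of graph groups}, Comment. Math. Helv. 73 (1998), 22--44.

\bibitem[RS77]{RS} F. Raymond and L. L. Scott, \emph{Failure of Nielsen's theorem in higher dimensions}, Arch. Math. 29 (1977), 643--654.

\bibitem[Rim59]{Rim} D. S. Rim, \emph{Modules over finite groups}, Ann. of Math. 69 (1959), 700--712.

\bibitem[Ser71]{Serre} J.-P. Serre, \emph{Cohomologie des groupes discrets}, in Prospects in Mathematics, Ann. of Math. Studies 70, 1971, 77--169.

\bibitem[Swa69]{Swan} R. G. Swan, \emph{Invariant rational functions and a problem of Steenrod}, Invent. Math. 7 (1969), 148--158.

\bibitem[Wal65]{Wall65} C. T. C. Wall, \emph{Finiteness conditions for CW-complexes}, Ann. of Math. 81 (1965), 56--69.

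\bibitem[Wal99]{WallBook} C. T. C. Wall, \emph{Surgery on Compact Manifolds}, second edition, Amer. Math. Soc., 1999.

\bibitem[Was97]{Washington} L. C. Washington, \emph{Introduction to Cyclotomic Fields}, second edition, Graduate Texts in Math. 83, Springer, 1997.

\end{thebibliography}
\end{document}
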